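# Topological complexity and Lusternik–Schnirelmann category of simply connected finite complexes are computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes the topological complexity, its higher analogues, and the Lusternik–Schnirelmann category of any finite simply connected simplicial complex. We prove that each of these invariants is the maximum of its values on the localizations at primes. We also prove that rational topological complexity equals module topological complexity, which yields additivity on products and the rational Iwase–Sakai conjecture. The existence of a motion planner with a given number of rules is expressed by a Diophantine system, and we show that its solution scheme over $\mathbb Q$ is empty or a retract of an affine space.

## 1. Introduction

The sectional category $\operatorname{secat}f$ of a map is the least $n$ such that its target is covered by $n+1$ open sets, over each of which $f$ has a homotopy section. The main examples [Fa, Ru] are
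$$\operatorname{cat}X=\operatorname{secat}(*\to X),\qquad \mathrm{TC}_r(X)=\operatorname{secat}(X\xrightarrow{\ \Delta\ }X^r),\qquad \mathrm{TC}=\mathrm{TC}_2 .$$

For a finite complex $X$, González [Go] proved that $\mathrm{TC}(X)+1$ is the least number of contiguity domains covering some iterated barycentric subdivision of $X\times X$. Such a cover is a piecewise-linear motion planner. Ortiz, Lara, González and Borat [OLGB] and Perez and Flores [PF] search for these covers by computer. Perez and Flores also show that the unsubdivided product can require more than $\mathrm{TC}(X)+1$ domains, even for spheres.

Searching through all subdivisions gives upper bounds that eventually reach $\mathrm{TC}(X)$, but it does not tell us when they have done so. We solve this problem for simply connected complexes.

**Theorem A.** *There is an algorithm that, given a finite simply connected simplicial complex $X$ and an integer $r\ge2$, computes $\operatorname{cat}X$ and $\mathrm{TC}_r(X)$. There is also an algorithm that outputs a subdivision of $X\times X$ and a cover of it by exactly $\mathrm{TC}(X)+1$ contiguity domains.*

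**Theorem B.** *For every finite simply connected complex $X$ and every $r\ge 2$,*
$$\operatorname{cat}X=\max_p\ \operatorname{cat}X_{(p)},\qquad \mathrm{TC}_r(X)=\max_p\ \mathrm{TC}_r(X_{(p)}),$$
*where $X_{(p)}$ is the localization at the prime $p$. In particular, these invariants agree on finite simply connected complexes of the same Mislin genus.*

Let $\operatorname{msecat}$ and $\mathrm{mTC}_r$ be the module lower bounds of [FGKV], recalled in Section 4. Let $\mathrm{TC}^M$ be monoidal topological complexity [IS].

**Theorem C.** *(a) For finite simply connected complexes $X$ and $X'$,*
$$\mathrm{TC}_r(X_{\mathbb Q})=\mathrm{mTC}_r(X),\qquad \mathrm{TC}(X_{\mathbb Q})=\mathrm{TC}^M(X_{\mathbb Q}),$$
$$\mathrm{TC}_r(X_{\mathbb Q}\times X'_{\mathbb Q})=\mathrm{TC}_r(X_{\mathbb Q})+\mathrm{TC}_r(X'_{\mathbb Q}).$$
*(b) For every map $f$ of simply connected CW complexes of finite type,*
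$$\operatorname{msecat}f\le\operatorname{secat}f_{\mathbb Q}\le\operatorname{msecat}f+1 .$$

### Previous results

*Computability.* An upper bound on sectional category is a lifting problem. Čadek, Krčál and Vokřínek [ČKV] solve lifting problems algorithmically in the stable range, where the dimension of the base is at most about twice the connectivity of the fibre. Manin [Ma] solves extension problems whose target is a rational H-space. In general, extension and lifting problems for simply connected spaces encode Hilbert's tenth problem and are undecidable [ČKMVW], [Ma, §1.4]. To my knowledge, Theorem A is new for both $\operatorname{cat}$ and $\mathrm{TC}$.

Simple connectivity cannot be dropped from Theorem A. Both invariants vanish exactly on contractible complexes, and contractibility is undecidable by Novikov's theorem. We claim no bound on the running time.

*Localization.* The question answered by Theorem B goes back to Toomer [To], and McGibbon [Mc] asked whether category is a genus invariant. For finite simply connected complexes, Cornea [Cor] proved $\operatorname{cat}X\le2\max_p\operatorname{cat}X_{(p)}$. Costoya [Cos] obtained the bound $\max_p\operatorname{cat}X_{(p)}+1$ when $X$ is rationally a product of odd spheres. Roitberg [Ro] showed that equality can fail for infinite complexes of finite type, so Theorem B needs finiteness.

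*Rational theory.* Hess [He] proved that rational category equals module category, and Félix, Halperin and Lemaire [FHL] used this to prove additivity. The analogue of Hess's theorem fails for the sectional category of general maps [St, FGKV], so the bound in Theorem C(b) is sharp. An algebraic description of $\mathrm{TC}(X_{\mathbb Q})$ was proposed in [JMP] and proved in [Ca]. Additivity was known for the lower bound $\mathrm{mTC}_r$ [CPV]. The rational form of the Iwase–Sakai conjecture $\mathrm{TC}=\mathrm{TC}^M$ was known for special classes, including formal spaces and spaces with finite-dimensional rational homotopy concentrated in odd degrees [CGV]. We do not prove the integral conjecture.

### Outline

Rationally, a motion planner is a retraction of a certain "join algebra". We construct retractions as $C_\infty$-morphisms, one arity at a time. Section 2 shows that all obstructions of arity at least two vanish, provided the retraction is standard over the diagonal. Each obstruction class turns out to be symmetric, and it also vanishes on shuffles. Section 3 shows that every retraction can be made standard over the diagonal.

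These arguments work with coefficients in any commutative $\mathbb Q$-algebra. Applied to the coordinate ring of the Diophantine system of Section 5, they give a polynomial retraction onto its solution scheme (Section 6). The Chinese remainder theorem then proves Theorems A and B.

## 2. Relative retractions are unobstructed

A *cdga* is a $\mathbb Z$-graded commutative cochain algebra over $\mathbb Q$. The algebras over a cdga $R$ form a model category, with quasi-isomorphisms as weak equivalences and surjections as fibrations [Hi]. For a cofibrant $R$-algebra $C$, put
$$\operatorname{Map}_R(C,C')_q=\operatorname{Hom}_{R\text{-alg}}(C,C'\otimes_{\mathbb Q}\Omega_q),$$
where $\Omega_q$ denotes the polynomial forms on $\Delta^q$. Modules are dg modules, and $\mathcal D(R)$ is the derived category. For semifree modules and Sullivan models, see [FHT].

In this section $\theta:R\to S$ is any surjection of cdgas, and $\varepsilon:K\to R$ is the inclusion of its kernel. Unmarked tensor products are over $R$. We write $K^{(n)}$ for the $n$-fold *derived* tensor power of $K$. Every $R$-module $M$ gives an exact triangle
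$$M\otimes^{\mathbf L}K\xrightarrow{1\otimes\varepsilon}M\xrightarrow{\ u\ }M\otimes^{\mathbf L}S\xrightarrow{\ w\ }(M\otimes^{\mathbf L}K)[1].\tag{1}$$

**Lemma 2.1.** *Let $n\ge2$. If a morphism $\varphi:K^{(n)}\to M$ in $\mathcal D(R)$ factors through $1\otimes\varepsilon:K^{(n)}\to K^{(n-1)}$, then $\varphi\sigma=\varphi$ for every permutation $\sigma$ of the factors.*

*Proof.* The morphisms $1\otimes\varepsilon,\ \varepsilon\otimes1:K^{(2)}\to K$ are equal, since both are the multiplication of the ideal $K$. Hence $1\otimes\varepsilon:K^{(n)}\to K^{(n-1)}$ is unchanged by precomposition with each transposition $(i\ n)$. These transpositions generate the symmetric group. ∎

### 2.1. Join algebras

Define $R$-algebras by homotopy pullback:
$$J_1=S,\qquad J_m=\operatorname{holim}\big(J_{m-1}\to J_{m-1}\otimes^{\mathbf L}S\leftarrow S\big).\tag{2}$$
Fix $m\ge2$. Let $C$ be a cofibrant model of $J_m$, built from $R$ by attaching free generators. Let $v:C\to S$ represent the projection to the right-hand term of (2). The module $\bar C=C/R$ is semifree. Put
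$$N=K^{(m-1)}\otimes^{\mathbf L}S .$$
This is an $S$-module, and we regard it as a $C$-module through $v$.

**Lemma 2.2.** *(a) There are an isomorphism $\bar C\cong K^{(m)}[1]$ in $\mathcal D(R)$ and a morphism $j:N\to C$ in $\mathcal D(C)$ such that $vj=0$ and the composite $N\to C\to\bar C$ is the morphism $w$ of (1) for $M=K^{(m-1)}$.*

*(b) Let $\mathfrak a$ be the kernel of the augmentation $S\otimes C\to S$ induced by $v$. As a nonunital commutative $S$-algebra, $\mathfrak a$ is quasi-isomorphic to an algebra with zero product.*

*Proof.* (a) By induction, the fibre of $R\to J_{m-1}$ is $K^{(m-1)}$. So the fibre of $S\to J_{m-1}\otimes^{\mathbf L}S$ is $N$. By (2), this is also the fibre of $C\to J_{m-1}$ as a $C$-module, which defines $j$.

The map $R\to C$ induces $u:K^{(m-1)}\to N$ on the fibres over $J_{m-1}$. The octahedral axiom identifies $\bar C$ with the cofibre of $u$, and identifies $N\to\bar C$ with $w$.

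Since $J_{m-1}$ maps to $S$, the map $S\to J_{m-1}\otimes^{\mathbf L}S$ has an $S$-linear retraction. The map $vj:N\to S$ from its fibre is therefore zero in $\mathcal D(S)$, hence in $\mathcal D(C)$.

(b) Using cofibrant models, write the augmented $S$-algebras $S\otimes^{\mathbf L}J_{m-1}$ and $S\otimes^{\mathbf L}S$ as $S\oplus\mathfrak d$ and $S\oplus\mathfrak e$. Put $\mathfrak b=\mathfrak d\otimes_S\mathfrak e$. Derived extension of scalars preserves homotopy pullbacks, so
$$\mathfrak a\simeq\operatorname{holim}(\mathfrak d\to\mathfrak d\oplus\mathfrak e\oplus\mathfrak b\leftarrow\mathfrak e).$$
The inclusion of the diagram of nonunital algebras $0\to\mathfrak b\leftarrow0$ induces a quasi-isomorphism of homotopy pullbacks. Thus
$$\mathfrak a\simeq\mathfrak b\otimes_{\mathbb Q}\ker(\Omega_1\to\mathbb Q\times\mathbb Q).$$
The right side contains $\mathfrak b\,dt$ as a quasi-isomorphic subalgebra with zero product. ∎

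Choose a semifree resolution $\tilde N\to N$ over $C$, and represent $j$ by a $C$-linear chain map $j:\tilde N\to C$. A null-homotopy of $vj$ lifts through the surjection $v$. We may therefore assume that $vj=0$ strictly.

### 2.2. Systems

We recall strictly unital $C_\infty$-morphisms in the language of twisting cochains [LV]. Put $V=sC=C[1]$ and $\bar V=s\bar C$. The bar construction $\mathsf BC=\bigoplus_{k\ge1}V^{\otimes k}$ has differential $b=b_1+b_2$, where $b_1$ is internal and $b_2$ multiplies adjacent entries. We write $\star$ for convolution with respect to deconcatenation. Signs follow the Koszul rule and are normalized so that the projection $s^{-1}:\mathsf BC\to C$ satisfies (3) below.

Let $L_k$ be the quotient of $\bar V^{\otimes k}$ by the nontrivial shuffle products. By Maschke's theorem, $L_k$ is a direct summand of $\bar V^{\otimes k}$ as a dg module.

A *system of length $k$* in an $R$-algebra $R'$ is a sequence of $R$-linear maps $f_i:V^{\otimes i}\to R'$ of degree one, for $1\le i\le k$, with the following properties. First, $f_1(s1)=1$. Second, $f_i$ factors through $L_i$ for $i\ge2$. Third, $f=\sum f_i$ satisfies
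$$df+fb+f\star f=0\tag{3}$$
on words of length at most $k$. In particular, a system of length one in $R$ is an $R$-module retraction $C\to R$.

Let $\partial$ denote the differential of a Hom complex. On words of length $k\ge2$, equation (3) reads
$$\partial f_k=-o_k,\qquad o_k=f_{k-1}b_2+\sum_{0<i<k}f_i\star f_{k-i}.$$
As usual for $C_\infty$-morphisms, the *obstruction* $o_k$ of a system of length $k-1$ is a cycle that vanishes on shuffles. It also vanishes on words containing $s1$, because the surviving terms cancel in pairs. So $o_k$ is a cycle in $\operatorname{Hom}_R(L_k,R')$.

Systems of length $k$ are thus represented by an $R$-algebra $\mathcal A_k$. Here $\mathcal A_0=R$ and $\mathcal A_1=\operatorname{Sym}_R(C)/(1_C-1)$. In general, $\mathcal A_k$ is obtained from $\mathcal A_{k-1}$ by freely attaching $L_k[-1]$, and each $\mathcal A_{k-1}\to\mathcal A_k$ is a cofibration. Put $\mathcal A=\bigcup_k\mathcal A_k$. The system $(s^{-1},0,0,\dots)$ defines a map $e:\mathcal A\to C$.

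The map $e$ is a quasi-isomorphism. To see this, filter $\mathcal A$ by the total number of letters. The stage with at most one letter is $C$, and $e$ is the identity there. The associated graded algebra is the unitalized commutative bar–cobar construction of $\bar C$ with zero product. Its parts of weight at least two are acyclic, since the commutative operad is Koszul [LV, §13.1]. So $\mathcal A$ is another cofibrant model of $J_m$.

Call a system in $R$ *relative* if
$$\theta f_1=vs^{-1},\qquad\theta f_i=0\quad(i\ge2).$$
A relative system of infinite length is the same as an $R$-algebra map $\Phi:\mathcal A\to R$ with $\theta\Phi=ve$.

### 2.3. Vanishing of the obstructions

**Theorem 2.3.** *For $k\ge2$, every relative system of length $k-1$ extends to a relative system of length $k$.*

*Proof.* Let $f$ be the given system. Since $v$ is multiplicative, $o_k$ takes values in $K$. We must show that it is a boundary in $\operatorname{Hom}_R(L_k,K)$. We first prove that the composite
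$$\bar V^{\otimes(k-1)}\otimes s\tilde N\xrightarrow{1\otimes sj}\bar V^{\otimes k}\xrightarrow{o_k}K[2]\tag{4}$$
is zero in $\mathcal D(R)$.

*Step 1: a twisted complex.* Choose a quasi-isomorphism $\eta:K\to E$ to a homotopically injective $R$-module. For a $C$-module $M$, let
$$\mathsf B(C;M)=\bigoplus_{i=0}^{k-1}V^{\otimes i}\otimes sM .$$
Its differential $b$ consists of the internal differentials and the products of adjacent entries, including the action on $M$.

Let $\mathcal H(M)$ consist of the $R$-linear maps $\varphi:\mathsf B(C;M)\to E$ that vanish whenever a $V$-entry is $s1$. Define
$$\delta\varphi=d\varphi-(-1)^{|\varphi|}\varphi b+f\star\varphi ,$$
where in $f\star\varphi$ the map $f$ is applied to a nonempty initial segment of the $V$-entries.

The operator $\delta$ preserves $\mathcal H(M)$. Indeed, if $s1$ is the first entry, its product with the next entry cancels against the term containing $f_1(s1)$. If it is a later entry, its two adjacent products cancel. Moreover,
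$$\delta^2\varphi=(df+fb+f\star f)\star\varphi=0,$$
because the initial segments have length at most $k-1$.

The maps supported on $i=k-1$ form a subcomplex
$$\mathcal T(M)=\operatorname{Hom}_R(\bar V^{\otimes(k-1)}\otimes sM,E),$$
on which $\delta=\partial$. Both $\mathcal T$ and $\mathcal H$ take quasi-isomorphisms of $C$-modules to quasi-isomorphisms. This follows by filtering by $i$, since $\bar V$ is semifree and $E$ is homotopically injective.

*Step 2: the inclusion $\mathcal T(\tilde N)\to\mathcal H(\tilde N)$ is injective on cohomology.* By Step 1 we may replace $\tilde N$ by $N$. The ideal $K$ annihilates $N$, so it annihilates the values of every $\varphi\in\mathcal H(N)$. Hence $f\star\varphi$ depends only on $\theta f=vs^{-1}$.

Since $N$ is an $S$-module and $S\otimes C=S\oplus\mathfrak a$, an element of $\mathcal H(N)$ is the same as an $R$-linear map defined on
$$\mathsf B_{<k}\mathfrak a\otimes_SsN,\qquad \mathsf B_{<k}\mathfrak a=\bigoplus_{i=0}^{k-1}(s\mathfrak a)^{\otimes_Si}.$$
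On this module $f\star\varphi$ vanishes, because $\mathfrak a$ is the kernel of the augmentation. Also $\mathfrak aN=0$. Therefore, as complexes,
$$\mathcal H(N)=\operatorname{Hom}_R(\mathsf B_{<k}\mathfrak a\otimes_SsN,\ E),$$
where $\mathsf B_{<k}\mathfrak a$ has its usual bar differential. The inclusion of $\mathcal T(N)$ is induced by the projection of semifree $S$-modules
$$\mathsf B_{<k}\mathfrak a\to(s\mathfrak a)^{\otimes_S(k-1)}.\tag{5}$$

The nonunital $S$-algebra $\mathfrak a$ is cofibrant. By Lemma 2.2(b), it has a quasi-isomorphism to an algebra $\mathfrak a_0$ with zero product, which we may take to be semifree as a module. For $\mathfrak a_0$, the projection (5) splits. Hence (5) has a section in $\mathcal D(S)$, and the claimed injectivity follows.

*Step 3: the composite (4) is zero.* Let $\hat\jmath:\mathsf B(C;\tilde N)\to\mathsf BC$ apply $sj$ to the last entry. It commutes with $b$ because $j$ is $C$-linear. Set $f_k=0$. The map $f\hat\jmath$ takes values in $K$, because $f$ is relative and $vj=0$. So $\varphi=\eta f\hat\jmath$ is an element of $\mathcal H(\tilde N)$, and
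$$\delta\varphi=\eta\,(df+fb+f\star f)\,\hat\jmath .$$
This vanishes for $i<k-1$ and equals $\eta\,o_k(1\otimes sj)$ for $i=k-1$. By Step 2 it is a boundary in $\mathcal T(\tilde N)$. Thus (4) is zero.

*Step 4: symmetry.* By Lemma 2.2(a),
$$\bar V^{\otimes k}\cong K^{(km)}[2k].$$
Each factor $\bar V\cong K^{(m)}[2]$ carries an even shift. Permuting the $k$ factors on the left therefore corresponds to permuting blocks on the right, with no additional sign.

By Step 3 and the triangle (1), the class $[o_k]$ factors through
$$1\otimes\varepsilon:K^{(km)}[2k]\to K^{(km-1)}[2k].$$
By Lemma 2.1 it is invariant under all permutations of the factors of $\bar V^{\otimes k}$. But $o_k$ vanishes on the $(1,k-1)$-shuffle product, which is a sum of $k$ permutations. Hence $k[o_k]=0$, and so $[o_k]=0$.

Since $\bar V^{\otimes k}$ is semifree, $o_k$ is a boundary in $\operatorname{Hom}_R(\bar V^{\otimes k},K)$. It is then a boundary in the direct summand $\operatorname{Hom}_R(L_k,K)$. ∎

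## 3. For graphs, every retraction is relative up to homotopy

Say that $\theta:R\to S$ is of *graph type* if
$$R=S\otimes_{\mathbb Q}F,\qquad\theta(a\otimes x)=a\,\gamma(x),$$
where $F$ is a finite-dimensional cdga model of a finite simply connected complex and $\gamma:F\to S$ is a cdga map. We assume this throughout the section.

Put $F^e=F\otimes_{\mathbb Q}F$. Then
$$H^0(F)=H^0(F\otimes^{\mathbf L}_{F^e}F)=\mathbb Q .\tag{6}$$
Indeed, $F\otimes^{\mathbf L}_{F^e}F$ models the free loop space of a simply connected complex, and that space is connected [FHT, §15(c)].

**Lemma 3.1.** *Let $N'$ be an $S$-module and $\varphi:N'\to R$ a morphism in $\mathcal D(R)$. Then $\theta\varphi:N'\to S$ is obtained by restriction of scalars from a morphism in $\mathcal D(S)$.*

*Proof.* Choose a semifree resolution $\alpha:P\to F$ over $F^e$, and a cycle $1\in P$ with $\alpha(1)=1$. Regard an $F$-module $M$ as an $F^e$-module by multiplication. Call an $F^e$-linear chain map $P\to M$ *elementary* if it is homotopic to $x\mapsto\alpha(x)y$ for some degree-zero cycle $y\in M$. Let $\mu:M\otimes_{\mathbb Q}F\to M$ be the action.

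We claim that $\mu\psi$ is elementary for every $F^e$-linear chain map $\psi:P\to M\otimes_{\mathbb Q}F$.

Since $F$ is finite-dimensional, $M\otimes_{\mathbb Q}F=\operatorname{Hom}_{\mathbb Q}(F^*,M)$. Hence, naturally in $M$,
$$\operatorname{Hom}_{F^e}(P,M\otimes_{\mathbb Q}F)=\operatorname{Hom}_F(M_0,M),\qquad M_0=P\otimes_FF^*,$$
where the last tensor product uses the second copy of $F$. By Yoneda's lemma it suffices to prove the claim for $M=M_0$.

The map $\alpha$ is a homotopy equivalence over either copy of $F$, so $M_0\to F^*$ is a quasi-isomorphism. By (6),
$$H^0\operatorname{Hom}_{F^e}(P,M_0)\cong H^0(P\otimes_{F^e}F)^*=\mathbb Q .$$
The elementary classes are the image of $H^0(M_0)=\mathbb Q$ in this group. That map is injective, since evaluation at $1$ is a left inverse. So every class is elementary, which proves the claim.

Now take $N'$ semifree over $S$. Then $N'\otimes_FP\to N'$ is a semifree resolution over $R=S\otimes_{\mathbb Q}F$, where the tensor product uses $\gamma$ and the first copy of $F$. For any $R$-module $M'$,
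$$\operatorname{Hom}_R(N'\otimes_FP,M')=\operatorname{Hom}_{F^e}\big(P,\operatorname{Hom}_S(N',M')\big).$$
Put $M=\operatorname{Hom}_S(N',S)$. Then $\operatorname{Hom}_S(N',R)=M\otimes_{\mathbb Q}F$, and $\theta$ induces $\mu$. By the claim, $\theta\varphi$ is represented by a cycle $y\in M$, that is, by an $S$-linear chain map $N'\to S$. ∎

**Lemma 3.2.** *In the triangle (1), let $g:(M\otimes^{\mathbf L}K)[1]\to S$ be a morphism in $\mathcal D(R)$. If $gw$ factors through $\theta$, then $g=0$.*

*Proof.* By Lemma 3.1, $gw:M\otimes^{\mathbf L}S\to S$ comes from $\mathcal D(S)$. Its adjoint $M\to S$ is $gwu=0$, so $gw=0$. Therefore $g=g'\circ(1\otimes\varepsilon)[1]$ for some $g':M[1]\to S$. By the same adjunction, $g'$ factors through $u[1]$. Since $u\circ(1\otimes\varepsilon)=0$, we get $g=0$. ∎

**Proposition 3.3.** *(a) If $R\to C$ has an $R$-module retraction, then there is a relative system of infinite length.*

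*(b) Every component of $\operatorname{Map}_R(\mathcal A,R)$ contains a relative system.*

*Proof.* Let $k\ge1$, and let $(f_1,\dots,f_k)$ be a system in $R$ whose first $k-1$ terms are relative. We claim that changing $f_k$ by a boundary of $\operatorname{Hom}_R(L_k,R)$ makes the system relative.

For $k=1$, put $g=\theta f_1-vs^{-1}$. This is a cycle in $\operatorname{Hom}_R(\bar V,S)$. Its composite with $sj$ is $\theta f_1\circ sj$, which factors through $\theta$. By Lemmas 2.2(a) and 3.2, $g$ is a boundary.

For $k\ge2$, put $g=\theta f_k$. Theorem 2.3 gives a relative extension $(f_1,\dots,f_{k-1},f_k')$. Then $f_k-f'_k$ is a cycle and $g=\theta(f_k-f'_k)$. By Lemma 3.2, $g$ is a boundary on $\bar V^{\otimes k}\cong K^{(km)}[2k]$, hence on the summand $L_k$.

In both cases $g=\partial\bar h$ for some $\bar h:L_k\to S$. Since $L_k$ is projective as a graded module, $\bar h$ lifts to $h:L_k\to R$. Replacing $f_k$ by $f_k-\partial h$ proves the claim. Part (a) follows from the case $k=1$ and Theorem 2.3.

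For (b), note that $f_k-\partial(th)$, with $t$ the coordinate in $\Omega_1$, gives a homotopy between the old and new systems that is constant on $\mathcal A_{k-1}$. The space $\operatorname{Map}_R(\mathcal A,R)$ is the limit of the tower of Kan fibrations $\operatorname{Map}_R(\mathcal A_k,R)$.

Given $\Phi:\mathcal A\to R$, suppose we have a path from $\Phi|_{\mathcal A_{k-1}}$ to a relative system. Lift it to a path starting at $\Phi|_{\mathcal A_k}$. By the claim, the endpoint is joined within its fibre to a relative system. Filling a horn gives a path from $\Phi|_{\mathcal A_k}$ to that system, lying over the previous path. These compatible paths define the required path in the limit. ∎

For an ordinary commutative $\mathbb Q$-algebra $T$, put
$$\operatorname{Sec}_m(T)=\pi_0\operatorname{Map}_R(\mathcal A,R\otimes_{\mathbb Q}T).$$
This is the set of homotopy classes of $R$-algebra maps $J_m\to R\otimes_{\mathbb Q}T$. As a functor of $T$, it depends only on the weak equivalence class of $\theta$.

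**Theorem 3.4.** *If $T\to T'$ is surjective and $T'\ne0$, then $\operatorname{Sec}_m(T)\to\operatorname{Sec}_m(T')$ is surjective.*

*Proof.* The map $\theta\otimes_{\mathbb Q}T$ is again of graph type, with join algebra $C\otimes_{\mathbb Q}T$. So Theorem 2.3 and Proposition 3.3 apply to systems in $R\otimes_{\mathbb Q}T$. The same holds for $T'$.

Represent a class over $T'$ by a relative system $f'$. Choose a $\mathbb Q$-linear section $\sigma:T'\to T$ with $\sigma(1)=1$. Then $f_1=\sigma f'_1$ is a relative system of length one that lifts $f'_1$.

Suppose that $(f_1,\dots,f_{k-1})$ is a relative lift. Extend it by some $g_k$ using Theorem 2.3, and let $\bar g_k$ be the image of $g_k$ over $T'$. Then $f'_k-\bar g_k$ is a cycle with values in $K\otimes_{\mathbb Q}T'$. Hence
$$f_k=g_k+\sigma(f'_k-\bar g_k)$$
is a relative extension that lifts $f'_k$. By induction, all of $f'$ lifts. ∎

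## 4. Proof of Theorem C

Let $f$ be a map of simply connected CW complexes of finite type, with surjective cdga model $\theta:R\to S$. By the Eilenberg–Moore and Mayer–Vietoris theorems, $J_m$ models the fibrewise join of $m$ copies of $f$. Also, $v$ models the canonical map from the source of $f$ to this join. We use the following standard descriptions [FGKV, CGV].

- $\operatorname{secat}f_{\mathbb Q}\le m-1$ if and only if $R\to J_m$ has a homotopy retraction of $R$-algebras.
- By definition, $\operatorname{msecat}f\le m-1$ if and only if $R\to J_m$ has a retraction in $\mathcal D(R)$. The invariant $\mathrm{mTC}_r$ is $\operatorname{msecat}$ of the $r$-fold diagonal.
- $\operatorname{relcat}f_{\mathbb Q}\le m-1$ if there is an algebra retraction whose composite with $\theta$ is homotopic to $v$. One has $\operatorname{secat}\le\operatorname{relcat}$, and $\mathrm{TC}^M$ is $\operatorname{relcat}$ of the diagonal.

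A *graph embedding* is a map
$$\iota=(1,g):A\to B=A\times U,$$
where $g:A\to U$ is a map of finite simply connected complexes. The inclusion $*\to X$ and the diagonals $X\to X\times X^{r-1}$ are graph embeddings.

**Lemma 4.1.** *Every graph embedding has a model of graph type.*

*Proof.* Let $M_U$ be the minimal model of $U$, and let $M_U\to S'\xrightarrow{\simeq}A_{PL}(A)$ be a relative Sullivan model of $g$. By the Künneth theorem, the multiplication $S'\otimes_{\mathbb Q}M_U\to S'$ models $\iota$.

Take $n>\dim U$. Divide $M_U$ by the acyclic ideal consisting of all elements of degree greater than $n$ and a complement to the cocycles in degree $n$. The quotient $F$ is finite-dimensional. Put $S=S'\otimes_{M_U}F$. Then $S\otimes_{\mathbb Q}F\to S$ is the required model. ∎

*Proof of Theorem C(a).* Suppose $\operatorname{msecat}\iota\le m-1$ for a graph embedding $\iota$. If $m=1$, then $\iota^*$ is injective on rational cohomology, so $U$ is rationally contractible and $\iota_{\mathbb Q}$ is an equivalence. If $m\ge2$, Proposition 3.3(a) gives $\Phi:\mathcal A\to R$ with $\theta\Phi=ve$. In either case $\operatorname{relcat}\iota_{\mathbb Q}\le m-1$. Therefore
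$$\operatorname{msecat}\iota=\operatorname{secat}\iota_{\mathbb Q}=\operatorname{relcat}\iota_{\mathbb Q}.$$
This gives the first two equalities. The third follows from the identity $\mathrm{mTC}_r(X\times X')=\mathrm{mTC}_r(X)+\mathrm{mTC}_r(X')$ of [CPV]. ∎

*Proof of Theorem C(b).* The first inequality is immediate. For the second, suppose that $R\to J_{m-1}$ has a module retraction. It induces a map of diagrams of modules
$$(J_{m-1}\to J_{m-1}\otimes_R^{\mathbf L}S\leftarrow S)\longrightarrow(R\to S\leftarrow S).$$
Passing to homotopy pullbacks gives a morphism $C\to R$ in the homotopy category of modules under $R$ and over $S$. There $C$ is cofibrant and $R$ is fibrant, so the morphism has a strict representative. That representative is a relative system of length one. By Theorem 2.3, it extends to an algebra retraction $\mathcal A\to R$. ∎

## 5. A Diophantine system

From now on, $\iota:A\to B=A\times U$ is a graph embedding of finite simply connected simplicial sets, each with one vertex. A simplicial complex is brought into this form by ordering its vertices and collapsing a spanning tree.

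Fix $m\ge2$, and put
$$\ell=\dim B,\qquad Y=B^m,\qquad Y'=\{(b_1,\dots,b_m):\text{some }b_i\in\iota(A)\}.$$
Writing $Y'_m$ for $Y'$, we have $Y'_1=A$ and
$$Y'_m=(Y'_{m-1}\times B)\cup_{Y'_{m-1}\times A}(B^{m-1}\times A).\tag{7}$$
So $Y'$ is simply connected. The Whitehead characterization of sectional category [GV] states that
$$\operatorname{secat}\iota\le m-1\iff\Delta:|B|\to|Y|\text{ is homotopic to a map into }|Y'|.\tag{8}$$

Let $\mathsf G$ be Kan's loop group functor and $\overline W$ the classifying space functor [GJ, Ch. V]. Curtis's theorem [Cu] says that, for a connected free simplicial group $\Pi$, the map $\Pi\to\Pi/\Gamma_c\Pi$ to the lower central series quotient is $\lceil\log_2c\rceil$-connected. Take $c=2^{\ell+6}$ and set
$$G=\mathsf GY/\Gamma_c\mathsf GY,\qquad G'=\mathsf GY'/\Gamma_c\mathsf GY' .$$
Then $\overline WG$ and $\overline WG'$ are simply connected Kan complexes with finitely generated homotopy groups. The natural maps
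$$Y\to\overline WG,\qquad Y'\to\overline WG'\tag{9}$$
are isomorphisms on homotopy and homology in degrees at most $\ell+4$.

Each $G_q$ and $G'_q$ is a finitely generated free nilpotent group, and basic commutators identify it with some $\mathbb Z^a$. In these coordinates, products, inverses and homomorphisms are given by integer-valued polynomials with rational coefficients [Ha]. These polynomials can be computed, for example from the Magnus embedding in a truncated free associative algebra.

The same polynomials define simplicial groups $G(T)$ and $G'(T)$ when $T$ is $\mathbb Z$, $\mathbb Z_{(p)}$, or a commutative $\mathbb Q$-algebra. Put
$$\mathcal X(T)=\overline WG(T),\qquad\mathcal X'(T)=\overline WG'(T).$$

The group $G(T)$ has a finite central series with quotients $(\Gamma_iG/\Gamma_{i+1}G)\otimes_{\mathbb Z}T$. These are connected, being quotients of tensor powers of the connected abelianization, tensored with $T$. The long exact homotopy sequences show that $\mathcal X(\mathbb Z)\to\mathcal X(T)$ is the localization for $T=\mathbb Z_{(p)}$ and for $T=\mathbb Q$. The same holds for $\mathcal X'$.

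Let $Z(T)$ be the set of pairs of simplicial maps
$$\xi:B\to\mathcal X'(T),\qquad h:B\times\Delta^1\to\mathcal X(T)$$
such that $h$ is a homotopy from $B\xrightarrow{\Delta}Y\to\mathcal X(T)$ to $B\xrightarrow{\xi}\mathcal X'(T)\to\mathcal X(T)$. Such a pair is determined by its values on finitely many nondegenerate simplices, subject to finitely many face and boundary relations. Hence
$$Z(T)=\{x\in T^n:P_1(x)=\dots=P_a(x)=0\}\tag{10}$$
for polynomials $P_i\in\mathbb Q[x_1,\dots,x_n]$ that can be computed from $\iota$ and $m$.

**Lemma 5.1.** *(a) $\operatorname{secat}\iota\le m-1$ if and only if $Z(\mathbb Z)\ne\emptyset$.*

*(b) If $\operatorname{secat}\iota_{(p)}\le m-1$, then $Z(\mathbb Z_{(p)})\ne\emptyset$.*

*Proof.* The maps (9) induce bijections on homotopy classes of maps from $B$, and their targets are Kan complexes. So (a) follows from (8).

For (b), formula (7) and the Mayer–Vietoris sequence show that the pair $(Y,Y')$ associated with $\iota_{(p)}$ is the localization of the pair associated with $\iota$. By (8) for $\iota_{(p)}$, the map $B\to Y_{(p)}$ factors up to homotopy through $Y'_{(p)}$. The map $Y'_{(p)}\to Y_{(p)}$ maps to $\mathcal X'(\mathbb Z_{(p)})\to\mathcal X(\mathbb Z_{(p)})$ in a homotopy commutative square, by localizing (9). This gives $\xi$ and $h$. ∎

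## 6. The solution scheme

In this section $T$ is a commutative $\mathbb Q$-algebra, and unmarked tensor products are over $\mathbb Q$. The set $Z(T)$ is the vertex set of the Kan complex
$$\mathcal Z(T)=\operatorname{hofib}_\Delta\big(\operatorname{Map}(B,\mathcal X'(T))\to\operatorname{Map}(B,\mathcal X(T))\big),$$
with the usual path-space model of the homotopy fibre. We compare $\pi_0\mathcal Z$ with the functor $\operatorname{Sec}_m$ of a model of $\iota$.

The functor $\mathcal X$ is a simplicial affine scheme over $\mathbb Q$. Let $\Omega(\mathcal X)$ be the cdga of simplicial maps $\mathcal X(T)\to\Omega_\bullet\otimes T$ that are natural in $T$. Equivalently, its elements are compatible families in $\Omega_q\otimes\mathcal O(\mathcal X_q)$. The next lemma is a version of Sullivan's realization theorem with coefficients. It holds equally for $\mathcal X'$.

**Lemma 6.1.** *(a) The restriction map $\Omega(\mathcal X)\to A_{PL}(\mathcal X(\mathbb Z))$ is a quasi-isomorphism.*

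*(b) If $M\to\Omega(\mathcal X)$ is a Sullivan model, then evaluation gives a weak equivalence $\mathcal X(T)\to\operatorname{Map}_{\mathbb Q}(M,T)$ for every $T$.*

*Proof.* (a) The simplicial de Rham theorem holds for any cosimplicial vector space, by Dupont's natural chain homotopy [Du]. So it suffices to show that polynomial cochains and arbitrary rational cochains on $\overline WG$ have the same cohomology.

Consider the bisimplicial set $(i,q)\mapsto G_q^i\times(WG)_q$ formed by the nerves of the actions of $G_q$ on $(WG)_q$. For fixed $q$, its projection to $(\overline WG)_q$ is a simplicial homotopy equivalence, since $(WG)_q=G_q\times(\overline WG)_q$. For fixed $i$, its projection to $G^i$ is a simplicial homotopy equivalence, by the standard contraction of $WG$. All these homotopies are built from group operations and simplicial operators, so they are polynomial.

Both kinds of cohomology can therefore be computed from the bisimplicial set $G_q^i$. For fixed $q$, we are then comparing polynomial and ordinary rational cohomology of a finitely generated torsion-free nilpotent group. These agree [Ho, No]; the Hochschild–Serre spectral sequences reduce this fact to the group $\mathbb Z$. Comparing the double complexes proves (a).

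(b) We may assume that $M$ is minimal. By (a), it has finitely many generators in each degree, all of degree at least two. Let $M^q_{\rm ind}$ be its indecomposables of degree $q$. Then $\operatorname{Map}_{\mathbb Q}(M,T)$ is simply connected, and
$$\pi_q\operatorname{Map}_{\mathbb Q}(M,T)=\operatorname{Hom}(M^q_{\rm ind},\mathbb Q)\otimes T .$$

Let $\mathfrak g$ be the simplicial Malcev Lie algebra of $G$. The exponential is an isomorphism of pointed simplicial sets $\mathfrak g\otimes T\to G(T)$. So $\mathcal X(T)$ is simply connected, and
$$\pi_q\mathcal X(T)=\pi_{q-1}(\mathfrak g)\otimes T .$$

The map induced on $\pi_q$ is natural in $T$, hence polynomial by Yoneda's lemma. It is additive, hence linear in characteristic zero. It therefore suffices to treat $T=\mathbb Q$. By (a) and Sullivan's theorem [BG], the composite
$$\mathcal X(\mathbb Z)\to\mathcal X(\mathbb Q)\to\operatorname{Map}_{\mathbb Q}(M,\mathbb Q)$$
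is a rationalization. So is the first map. Hence the second is a weak equivalence. ∎

**Proposition 6.2.** *There is a bijection $\pi_0\mathcal Z(T)\cong\operatorname{Sec}_m(T)$, natural in $T$.*

*Proof.* Put $R=A_{PL}(B)$. Choose a Sullivan model $M\to\Omega(\mathcal X)$ and a relative Sullivan model $M\to M'\xrightarrow{\simeq}\Omega(\mathcal X')$. Since $B$ is finite, the standard map
$$\operatorname{Map}_{\mathbb Q}(M,R\otimes T)\to\operatorname{Map}(B,\operatorname{Map}_{\mathbb Q}(M,T))$$
is a weak equivalence, by induction on the simplices of $B$. The same holds for $M'$. By Lemma 6.1, $\mathcal Z(T)$ is naturally equivalent to the homotopy fibre of
$$\operatorname{Map}_{\mathbb Q}(M',R\otimes T)\to\operatorname{Map}_{\mathbb Q}(M,R\otimes T)\tag{11}$$
over the composite $M\to A_{PL}(Y)\xrightarrow{\Delta^*}R\to R\otimes T$.

By (9), the compatible maps $M\to A_{PL}(Y)$ and $M'\to A_{PL}(Y')$ have relative Sullivan models with generators in degrees at least $\ell+4$. The cohomology of $R\otimes T$ vanishes above degree $\ell$. By obstruction theory, replacing $M,M'$ in (11) by cofibrant models of $A_{PL}(Y),A_{PL}(Y')$ changes neither the components nor the fundamental groups of the two mapping spaces. So it does not change $\pi_0$ of the homotopy fibre.

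After this replacement, the homotopy fibre is the derived space of $R$-algebra maps
$$R\otimes^{\mathbf L}_{A_{PL}(Y)}A_{PL}(Y')\longrightarrow R\otimes T .$$
By (7) and the Künneth theorem, the algebras on the left satisfy the recursion (2), starting from $A_{PL}(A)$. Here we use that $A_{PL}$ takes (7) to a homotopy pullback and that derived extension of scalars preserves homotopy pullbacks. The algebra on the left is therefore $J_m$. ∎

Let $I=(P_1,\dots,P_a)\subset\mathbb Q[x_1,\dots,x_n]$ be the ideal of the system (10).

**Theorem 6.3.** *Either $1\in I$, or there is a polynomial map $\rho=(\rho_1,\dots,\rho_n)$ with rational coefficients such that*
$$P_i\circ\rho=0\quad\text{for all }i,\qquad\rho_j-x_j\in I\quad\text{for all }j.\tag{12}$$
*That is, the solution scheme is empty or a retract of $\mathbb A^n_{\mathbb Q}$.*

*Proof.* Suppose $1\notin I$. Put $T=\mathbb Q[x_1,\dots,x_n]$ and $T'=T/I$. Let $z'=(x_1,\dots,x_n)\in Z(T')$ be the tautological solution. By Lemma 4.1, Theorem 3.4 and Proposition 6.2, there is $z\in Z(T)$ whose image is joined to $z'$ by an edge of $\mathcal Z(T')$.

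This edge lifts to an edge starting at $z$. Indeed, $G(T)\to G(T')$ and $G'(T)\to G'(T')$ are surjective, so $\mathcal X(T)\to\mathcal X(T')$ and $\mathcal X'(T)\to\mathcal X'(T')$ are Kan fibrations. First lift the homotopy of $\xi$. Then lift the homotopy of $h$, which is a map on $B\times\Delta^1\times\Delta^1$ with its lift prescribed over three sides of the square.

The endpoint of the lifted edge is an element $\rho\in Z(T)\subset T^n$ that reduces to $z'$. This is exactly (12). ∎

## 7. Proofs of Theorems A and B

When $1\notin I$, choose $\rho$ as in (12), and let $\nu\ge1$ be a common denominator of its coefficients.

**Lemma 7.1.** *The following are equivalent.*

1. $Z(\mathbb Z)\ne\emptyset$.
2. $Z(\mathbb Z_{(p)})\ne\emptyset$ *for every prime* $p$.
3. $1\notin I$, *and* $\rho(y)\in\mathbb Z^n$ *for some* $y\in\{0,\dots,\nu-1\}^n$.

*Proof.* Clearly 1 implies 2, and 3 implies 1 because $\rho$ takes values in the solution set.

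Assume 2. Then $1\notin I$. For each prime $p\mid\nu$, choose $z_p\in Z(\mathbb Z_{(p)})$. By the Chinese remainder theorem there is $y\in\{0,\dots,\nu-1\}^n$ with $y\equiv z_p\pmod{\nu\mathbb Z_{(p)}}$ for all these primes. The map $\nu\rho$ has integer coefficients, and $\rho(z_p)=z_p$. Hence
$$\nu\rho(y)\equiv\nu\rho(z_p)=\nu z_p\equiv0\pmod{\nu\mathbb Z_{(p)}}.$$
So $\rho(y)$ is integral at every $p\mid\nu$. It is integral at all other primes by the choice of $\nu$. ∎

The value zero, which corresponds to $m=1$, is handled directly. Since $\iota$ has a retraction, $\operatorname{secat}\iota=0$ holds exactly when $\iota$ is a homotopy equivalence, that is, when $\tilde H_*(U;\mathbb Z)=0$. Likewise, $\operatorname{secat}\iota_{(p)}=0$ holds exactly when $\tilde H_*(U;\mathbb Z_{(p)})=0$.

*Proof of Theorem B.* We show that
$$\operatorname{secat}\iota=\max_p\ \operatorname{secat}\iota_{(p)}$$
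for every graph embedding. By the preceding paragraph, one side is zero if and only if the other is.

Let $m\ge2$. If $\operatorname{secat}\iota\le m-1$, then localizing (8) gives $\operatorname{secat}\iota_{(p)}\le m-1$ for all $p$. Conversely, suppose these local inequalities hold. Lemma 5.1(b) gives $Z(\mathbb Z_{(p)})\ne\emptyset$ for all $p$. Lemma 7.1 then gives $Z(\mathbb Z)\ne\emptyset$, and Lemma 5.1(a) gives $\operatorname{secat}\iota\le m-1$.

Apply this to $*\to X$ and to $X\to X^r$. ∎

*Proof of Theorem A.* The following algorithm computes $\operatorname{secat}\iota$ for any graph embedding. If $\tilde H_*(U;\mathbb Z)=0$, output $0$. Otherwise carry out these steps for $m=2,3,\dots$.

1. Compute the polynomials (10) and a Gröbner basis of $I$. If $1\in I$, pass to the next $m$.
2. Enumerate $n$-tuples of rational polynomials until one satisfies (12). Each test is effective, and the search ends by Theorem 6.3.
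3. Test the finitely many vectors $y$ of Lemma 7.1. If some $\rho(y)$ is integral, output $m-1$. Otherwise pass to the next $m$.

By Lemmas 5.1(a) and 7.1, stage $m$ decides whether $\operatorname{secat}\iota\le m-1$. The algorithm stops because $\operatorname{secat}\iota\le\dim B$. Applied to $*\to X$ and to $X\to X^r$, it computes $\operatorname{cat}X$ and $\mathrm{TC}_r(X)$.

Finally, compute $k=\mathrm{TC}(X)+1$. For a given subdivision level and a given bound on the length of contiguity chains, the existence of a cover by $k$ domains is a finite problem. By González's theorem [Go], such a cover exists for some level and length. Enumerating these pairs finds one. ∎
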